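# On the Subspace Theorem with coefficients moving in a group of finite rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Subspace Theorem for linear forms whose coefficients depend on a point $x$ of a group of finite rank in the product of an abelian variety and a torus. The height of $x$ is unrestricted, the unknowns are algebraic of arbitrary degree, and the exceptional subspaces depend rationally on $x$. In particular, the successive minima of a vector bundle at such points of an abelian variety are given asymptotically by its Harder–Narasimhan slopes.

In the paper [CZ1], Corvaja and Zannier proved that the greatest prime factor of $(ab+1)(ac+1)$, for integers $a>b>c>0$, tends to infinity with $a$. The linear forms arising there have coefficients which depend on two $S$-units. They become forms with constant coefficients once monomials in these units are taken as new variables. The same device gives the bounds for greatest common divisors in [BCZ] and [L1], and the results on continued fractions in [CZ2]. It is not available on abelian varieties, where the g.c.d. bound was recently proved in dimension two by Levin [L2]. Ru and Vojta [RV] allow arbitrary moving coefficients, but only of height negligible compared with that of the unknown. In general this restriction is necessary.

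In this note we remove it when the coefficients depend on a point of a group of finite rank.

Let $K$ be a number field and $S$ a finite set of its places. The places $w$ of $\overline{\mathbf Q}$ above a place $v$ of $K$ carry a Galois-invariant probability measure. We write $\int$ for integration over $w|v$ followed by summation over all $v$. Absolute values are normalized so that $h(y)=\int\log\|y\|_w$ is the absolute height, where $\|\cdot\|_w$ is the maximum norm. We put $H=e^h$.

Let $A\subset\mathbf P^b$ be an abelian variety over $K$, with hyperplane bundle $\mathcal H$. Let $G=A\times\mathbf G_m^t$, and let $\Gamma$ be the division group of a finitely generated subgroup of $G(K)$. For $x=(z,u)\in\Gamma$ and $\alpha\in\mathbf Z^t$, the number $|u^\alpha|_w$ depends only on the place $v$ below $w$. A *polynomial on $G$* of degree $a$ is a finite sum $f=\sum f_\alpha U^\alpha$, where the $f_\alpha$ are forms of degree $a$ on $A$. We put $H(x)=H(z)H(u)$ and
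$$|f(x)|_w=\Big|\sum f_\alpha(z)u^\alpha\Big|_w\|z\|_w^{-a},\qquad [f]_v(x)=\max_{f_\alpha\ne0}|u^\alpha|_v .$$

**Theorem 1.** *For $v\in S$, let $L_{v1},\dots,L_{vn}$ be linear forms in $n$ variables whose coefficients are polynomials on $G$ over $K$, of the same degree, with determinant $\Delta_v\neq0$. Let $\epsilon>0$. Then there are finitely many nonzero linear forms $L'$, with polynomials on $G$ as coefficients, having the following property. Every solution $x\in\Gamma$, $y\in\overline{\mathbf Q}^{\,n}\setminus\{0\}$ of*
$$\prod_{v\in S}\prod_{j=1}^n\max_{w|v}\frac{|L_{vj}(x;y)|_w}{\|y\|_w}\le H(y)^{-n-\epsilon}H(x)^{-\epsilon}\prod_{v\in S}[\Delta_v]_v(x),\tag{1}$$
*with $H(x)H(y)$ sufficiently large, satisfies one of the equations $L'(x;y)=0$.*

For $G=0$ this is the absolute Subspace Theorem of [ES], in qualitative form. The torus is handled by the device of [CZ1], so the substance lies in the abelian factor. In the next two theorems and their corollaries we take $G=A$.

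For a divisor $D$ with Weil functions $\lambda_{D,w}$, put $\lambda_v(D,P)=\min_{w|v}\lambda_{D,w}(P)$. If $P$ is $K$-rational, this is the usual Weil function. On any projective variety, $h$ denotes a nonnegative ample height.

**Theorem 2.** *Let $\pi:X\to A$ be a surjective morphism from a smooth projective variety over $K$. Let $L$ be a line bundle on $X$ such that $\pi_*L$ has rank $r\ge1$. For $v\in S$, let $D_{v1},\dots,D_{vr}$ be the closures of the zero divisors of a basis of sections of $L$ on the generic fibre. Then, for $\epsilon>0$,*
$$\sum_{v\in S}\sum_{j=1}^r\lambda_v(D_{vj},P)+h_{\det\pi_*L}(\pi P)\le r\,h_L(P)+\epsilon h(P)+O(1)\tag{2}$$
*for all $P\in X(\overline{\mathbf Q})$ with $\pi P\in\Gamma$, outside the zeros of finitely many nonzero sections of bundles $L\otimes\pi^*\mathcal H^a$.*

The proof also gives an exact result. Let $\mathcal E$ be a vector bundle of rank $r$ on $A$. Lines in its fibres have a height, attached to the dual of the tautological bundle. Let $\lambda_i(x)$ be the infimum of the numbers $\lambda$ such that the lines of height at most $\lambda$ in $\mathcal E_x(\overline{\mathbf Q})$ span a space of dimension at least $i$.

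**Theorem 3.** *Let $x_k\in\Gamma$ be a sequence with $h(x_k)\to\infty$, having only finitely many terms in each proper subvariety of $A$. Suppose that $\deg D=\lim h_D(x_k)/h(x_k)$ exists for every line bundle $D$. Let $\mu_1\ge\dots\ge\mu_r$ be the slopes of the least concave majorant of the points $(\operatorname{rank}\mathcal F,\deg\det\mathcal F)$, where $\mathcal F$ runs through the subsheaves of $\mathcal E$. Then $\lambda_i(x_k)/h(x_k)\to-\mu_i$.*

This is an arithmetic counterpart of the Mehta–Ramanathan restriction theorem. We note three consequences of Theorems 1 and 2. The first extends the classical comparison of heights on curves to covers of any dimension.

**Corollary 1.** *Let $\pi$ be generically finite of degree $\nu$, and let $L$ be any line bundle on $X$, with norm $\operatorname{Nm}L$. Outside a proper closed subset, all $P\in X(\overline{\mathbf Q})$ with $\pi P\in\Gamma$ satisfy*
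$$|h_L(P)-\nu^{-1}h_{\operatorname{Nm}L}(\pi P)|\le\epsilon h(P)+O(1).$$

**Corollary 2.** *Suppose that, outside a closed subset of $A$ of codimension at least two, $X$ is the projective bundle of a vector bundle. Let $L$ be $\mathcal O(1)$ on the generic fibre. Outside a proper closed subset, all $P\in X(\overline{\mathbf Q})$ with $\pi P\in\Gamma$ satisfy*
$$\sum_{v,j}\lambda_v(D_{vj},P)+h_{K_X}(P)\le\epsilon h(P)+O(1).$$

This is Vojta's inequality with the discriminant term deleted. It applies to smooth blow-ups of $A$, and to the $d$-th symmetric power of a pointed curve of genus at most $d$.

**Corollary 3.** *Let $f$ be a nonconstant rational function on an elliptic curve $E$, both over $\mathbf Q$, and let $\epsilon>0$. For all but finitely many $P\in E(\mathbf Q)$, the partial quotients of $f(P)$ are at most $H(P)^\epsilon$ in absolute value. Hence the length of the continued fraction of $f(P)$ tends to infinity.*

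Proofs of Vojta's conjecture for points of bounded degree were announced in December 2026, by Alpöge and a collaborator and by OpenAI (see [O] and the account in [L2]). They cover Corollary 2 for points over a fixed number field, and can be expected to give other statements above for such points. We do not use them. That conjecture bounds the degree, carries a discriminant term, and provides only a Zariski closed exceptional set, so it does not contain our theorems. Our results are ineffective.

The proof follows the method of Vojta [V] and Faltings [F], whose standard steps are also used in [L2]. We use the law of large numbers for weights as in Faltings–Wüstholz [FW]. Auxiliary sections are counted by Morse inequalities combined with an averaging argument, an idea taken from Demailly's work on jets [D2]. The study of gaps between successive minima is modelled on [FW] and [EF].

We first recall four results.

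**Product Theorem** ([F]; [E], Corollary). *Given $m,n$ and $\delta>0$, there is $c$ with the following property. Let $F\ne0$ be a form over $\overline{\mathbf Q}$ on $(\mathbf P^n)^m$, of multidegree $(d_i)$ with $d_i/d_{i+1}\ge c$. Suppose that every nonzero Taylor coefficient of $F$ at $(\xi_1,\dots,\xi_m)$ has order $(J_i)$ satisfying $\sum|J_i|/d_i\ge\delta$. Then some $\xi_i$ is a zero of a nonzero form of degree at most $c$ and height at most $c\,(h(F)+\sum d_j)/d_i$.*

**Absolute Siegel Lemma** ([DP], Lemme 4.7, after Zhang). *A subspace of $\overline{\mathbf Q}^N$ of dimension $r$ and Euclidean Plücker height $h_0$ contains a nonzero vector of height at most $h_0/r+\log r+1$.*

**Absolute Minkowski Theorem** ([RT]; [EF], Proposition 9.2). *Let $W$ be an $r$-dimensional space over a number field. At each place take a weighted maximum norm in some basis, using a fixed basis with weights $1$ at almost all places. Let $h'$ be the resulting height. Then $W\otimes\overline{\mathbf Q}$ has a basis with $\sum h'(y_i)\le h'(y_1\wedge\dots\wedge y_r)+c(r)$.*

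**Morse Inequality** ([D1]). *Let $\mathcal N$ be a Hermitian line bundle with Chern form $\Psi$ on a compact complex manifold of dimension $N$. Then $h^0(\mathcal N^\kappa)\ge\frac{\kappa^N}{N!}\int\Psi^N-o(\kappa^N)$. The integral is over the set where $\Psi$ is nondegenerate with at most one negative eigenvalue.*

All our proofs are by contradiction and concern sequences. We fix a nonprincipal ultrafilter on $\mathbf N$; limits in $k$ and the words "almost all $k$" refer to it. Let $T_k\to\infty$. Identify two sequences of algebraic numbers if they agree for almost all $k$. Those of height $O(T_k)$ then form a field $\Omega$, and those of height $o(T_k)$ form a subfield $\Omega_0$. Both are algebraically closed. We embed $\Omega$ in $\mathbf C$, over $\overline{\mathbf Q}$.

For $0\ne y\in\Omega^N$, put $\mathfrak h(y)=\lim h(y_k)/T_k$. The construction of Weil heights uses only finitely many polynomial identities at a time. Hence, for a point $P\in Y(\Omega)$ of a projective variety over $\Omega_0$, it gives numbers $\mathfrak h_D(P)$ which are additive and functorial in the line bundle $D$. They are nonnegative for ample $D$, so they depend only on the numerical class of $D$. If sections $s_j$ of $D$ do not all vanish at $P$, then $\mathfrak h((s_j(P))_j)\le\mathfrak h_D(P)$. The *closure* of $P$ is the smallest subvariety over $\Omega_0$ containing it.

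A *system* consists, for each $v\in S$, of a finite family of linear forms $\sigma$ over $\overline{\mathbf Q}$ with real weights $c(\sigma)$. Each family must contain the coordinates, with weight $0$. Weights of monomials are obtained by addition. We put
$$\|y_k\|'_w=\max_\sigma|\sigma(y_k)|_we^{c(\sigma)T_k}\qquad(w|v,\ v\in S),$$
and $\|y_k\|'_w=\|y_k\|_w$ at the other places. These norms define $h'(y_k)$ and $\mathfrak h'(y)$.

Until the proof of Theorem 1 we take $G=A$, and $x\in A(\Omega)$ denotes a sequence of points of $\Gamma$. For an ample class $M=i\sum d\zeta_j\wedge d\bar\zeta_j$ on $A$, let $|\cdot|_M$ be the norm on invariant $1$-forms in which the $d\zeta_j$ are orthonormal.

**Proposition 1.** *Let $A\times\mathbf P^N$ be embedded by a line bundle $\mathcal L$ in a projective space carrying a system. Let $P$ be an $\Omega$-point above $x$. Let $Y$ be its closure, of dimension $n$, with homogeneous coordinate ring $\bigoplus R_d$. Let $s_v(d)$ be the largest total weight of a basis of $R_d$ consisting of monomials in the family attached to $v$. Let $M\in{\rm NS}(A)_{\mathbf Q}$ be ample, and suppose that*
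$$n\int_Y i\theta\wedge\bar\theta\wedge c_1(\mathcal L)^{n-1}<|\theta|_M^2\int_Yc_1(\mathcal L)^n\tag{3}$$
*for all invariant holomorphic $1$-forms $\theta\ne0$ on $A$. Then*
$$\mathfrak h'(P)\ge\mathfrak h_M(x)+\mu,\qquad\text{where}\quad\mu=\liminf_{d\to\infty}\ \sum_{v\in S}\frac{s_v(d)}{d\dim R_d}.$$

*Proof.* If $n=0$, then $\mathfrak h_M(x)=0$, and both $\mathfrak h'(P)$ and $\mu$ equal $\sum_v\max\{c(\sigma):\sigma(P)\ne0\}$. So let $n\ge1$. Change coordinates over $\overline{\mathbf Q}$ so that $X_0,\dots,X_n$ have no common zero on $Y$. Adding the new coordinates to the families with weight $0$ does not change $\mathfrak h'$ and does not decrease $\mu$.

For $v\in S$, take a Gröbner basis of the relations on $Y$ among the forms attached to $v$. Use a graded order in which, in each degree, monomials of smaller weight are larger. The standard monomials $B_v(d)$ form a basis of $R_d$ of weight $s_v(d)$. Let $B_0(d)$ be a basis obtained in the same way from the coordinates alone.

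These data are defined over a finitely generated subring of $\Omega_0$. For almost all $k$ they specialize to an irreducible variety $Y_k\ni P_k$ over $\overline{\mathbf Q}$, with the same homology class as $Y$. The specialized Gröbner bases show that the sets $B_v(d)$, $B_0(d)$ remain bases on $Y_k$ for all $d$. There are numbers $\eta_k=o(T_k)$ with $\eta_k\ge1$, and $\beta_w,\rho_w\ge1$ depending on $k$, with
$$\int\log\beta_w\le\eta_k,\qquad\int\log\rho_w=O(T_k),$$
such that the following hold.

(a) On $Y_k$, a monomial of degree $d$ in our forms is a combination of $B_0(d)$ with coefficients at most $\beta_w^d$. Indeed, each step of Gröbner reduction lowers a fixed positive integral weight, so the reduction has depth $O(d)$.

(b) On $Y_k$ we have $\|X\|_w\le\beta_w\max_{j\le n}|X_j|_w$. This follows from the integral equations of the coordinates over $\Omega_0[X_0,\dots,X_n]$.

(c) The functions $\xi=(X_1/X_0,\dots,X_n/X_0)$ give local parameters on $Y_k$ at $P_k$. The Taylor coefficient of order $J\ne0$ of each $\sigma/X_0$ is at most $\rho_w^{|J|}$. Indeed, $\sigma(P)/X_0(P)$ is a simple root of its minimal polynomial over $\Omega_0(\xi(P))$. We apply Eisenstein's estimate to this equation, shifted to $P_k$, where it has height $O(T_k)$.

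Since the coordinates of $\xi(P)$ are algebraically independent over $\Omega_0$, we also have:

(d) For each $c$ there is $\eta>0$ such that, for almost all $k$, no nonzero polynomial of degree at most $c$ and height at most $\eta T_k$ vanishes at $\xi(P_k)$.

Write $M=\mathcal H'/q$, where $\mathcal H'$ is very ample, symmetric and projectively normal, with coordinates $Z_j$. Fix $\delta\in(0,1)$. We shall choose, in this order, an integer $m$, indices $k_1,\dots,k_m$, positive integers $a_1,\dots,a_m$ and a large integer $\kappa$. No implied constant depends on $k_i,a_i,\kappa$. Those in terms $O(\delta)$ do not depend on $\delta$ or $m$ either. We abbreviate $k_i$ to $i$ in subscripts.

Put $d_i=\kappa qma_i^2$, and let $\phi:\prod Y_i\to A$ be the map $\sum a_ix_i$. On the product of resolutions of the $Y_i$, consider
$$\mathcal N=(\mathcal L^{d_1}\boxtimes\dots\boxtimes\mathcal L^{d_m})\otimes\phi^*\mathcal H'^{-\kappa}.$$
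Let $\mathcal R=\bigotimes R_{d_i}(Y_i)$.

We first count the sections of $\mathcal N$. Fix a Kähler form $\omega\in c_1(\mathcal L)$ on $A\times\mathbf P^N$, and let $\omega_M$ be the invariant form in $M$. The Chern form of $\mathcal N$ is $\kappa qm\Psi$, where
$$\Psi=\sum a_i^2\omega_i-m^{-1}\phi^*\omega_M .$$
At a smooth point $y$ of $Y_i$, let $Q(y)$ be the Hermitian form $\theta\mapsto|\theta|_{T_yY_i}|_\omega^2$, viewed as an operator by means of $|\cdot|_M$. It is bounded uniformly in $y$ and $i$. Its mean $Q_0$, for the probability measure proportional to $\omega^n$, depends only on the homology class of $Y_i$. Condition (3) says that $Q_0<I$.

For the metrics $\sum a_i^2\omega_i$ and $\omega_M$, the operator $d\phi\,(d\phi)^*$ corresponds to $\sum Q(y_i)$; the factors $a_i$ cancel. Put $\bar Q=m^{-1}\sum Q(y_i)$. Then $\Psi$ has as many negative eigenvalues as $I-\bar Q$, and
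$$\Psi^{mn}=\det(I-\bar Q)\,\Big(\sum a_i^2\omega_i\Big)^{mn}.$$
After normalization, the last volume form is the product of our probability measures. By Chebyshev's inequality, $\bar Q\to Q_0$ in probability as $m\to\infty$, uniformly in the $k_i$ and $a_i$. Put $\gamma=\frac12\det(I-Q_0)>0$. The Morse Inequality gives, for large $m$ and then large $\kappa$,
$$h^0(\mathcal N)\ge\gamma\dim\mathcal R.\tag{4}$$

Let $\mu_{vi}=s_v(d_i)/(d_i\dim R_{d_i})$. For large $\kappa$ we have $\sum_v\mu_{vi}\ge\mu-\delta$. Call a product of monomials from $B_v(d_1),\dots,B_v(d_m)$, of weights $c_1,\dots,c_m$, *good* if
$$\sum_i c_i/d_i\ge\sum_i\mu_{vi}-\delta m .$$
By Chebyshev's inequality, the proportion of products which are not good is at most a fixed constant times $\delta^{-2}m^{-1}$.

A section $F$ of $\mathcal N$ gives sections $F_j=F\cdot\phi^*Z_j^\kappa$ of $\boxtimes\mathcal L^{d_i}$. Among the latter, $\mathcal R$ has codimension $o(\dim\mathcal R)$ as $\kappa\to\infty$. We require every $F_j$ to lie in $\mathcal R$ and, for every $v\in S$, in the span of the good products. We now fix $m$ so large that, by (4), these $F$ form a space of dimension at least $\frac\gamma2\dim\mathcal R$.

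Next we choose the points. As $\Gamma$ has finite rank, $x_k/\sqrt{T_k}$ has a limit $x_\infty$ in the Néron–Tate space $\Gamma\otimes\mathbf R$, and $\hat h_M(x_\infty)=\mathfrak h_M(x)$. Take the $k_i$ so that:

- $x_i/\sqrt{T_i}$ and $h'(P_i)/T_i$ are within $\delta$ of their limits;
- $T_1$ and the ratios $T_{i+1}/T_i$ are very large;
- the ratios $\eta_i/T_i$ are very small.

Then take integers $a_i$ such that all $a_i^2T_i$ agree up to a factor $1+\delta$. Thus $\Theta\le d_iT_i\le(1+\delta)\Theta$ for some $\Theta$. Put $E=\sum d_i\eta_i$. We can make $E/\Theta$ as small as we wish.

Near $(P_1,\dots,P_m)$, the map $\phi$ is given by forms $\Phi_j$ of degree $O(a_i^2)$ in the $i$-th block and of height $O(\sum a_i^2)$. To see this, note that addition on $A$ is covered by finitely many tuples of forms of some bidegree $(c,c)$. Multiplication by an integer $p$ is given by forms of degree $p^2$ without common zeros. Take $p^2>c$, write $a_i$ in base $p$, and add the terms in increasing order.

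Take as unknowns the coefficients of the $F_j$ on products of the $B_0(d_i)$ and, for each $v\in S$, on the good products. The equations state that these expressions agree and that $F_j\Phi_l^\kappa=F_l\Phi_j^\kappa$. By (a) they have height $O(E)$. The dimension of the solution space is at least a fixed fraction of the number of unknowns. So the Absolute Siegel Lemma gives a nonzero solution of height $O(E)$.

Fix $l$ with $Z_l(\sum a_ix_i)\ne0$; then $F_l\neq0$. Expand $F_l/\prod X_0^{d_i}$ at $(P_1,\dots,P_m)$ in the parameters of (c). Choose a nonzero coefficient, of order $J=(J_i)$, with $\sum|J_i|/d_i$ minimal. We claim that
$$\sum|J_i|/d_i\le\delta.\tag{5}$$

Suppose not. The projection $\prod Y_i\to(\mathbf P^n)^m$ is finite, of degree $\nu=(\deg Y)^m$. The norm of $F_l$ is a nonzero form of multidegree $(\nu d_i)$. By (b) we can bound it on the unit polydiscs, so it has height $O(E)$. Its quotient by $F_l$ is integral over the polynomial ring, hence regular at our smooth point. So the Product Theorem applies with $\delta/\nu$. It shows that some $\xi(P_i)$ is a zero of a polynomial of bounded degree and of height $O(E/d_i)=O(T_iE/\Theta)$. This contradicts (d), and (5) follows.

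Let $f_j$ be the coefficient of order $J$ of $F_j/\prod X_0^{d_i}$. By minimality, the vector $f=(f_j)$ is a nonzero multiple of $(Z_j(\sum a_ix_i)^\kappa)_j$. Hence
$$h(f)=\kappa q\,\hat h_M\Big(\sum a_ix_i\Big)+O(\kappa)=m\Theta\big(\mathfrak h_M(x)+O(\delta)\big)+O(E).\tag{6}$$

We now bound $f$ from above. Put $N_{iw}=\|P_i\|'_w/|X_0(P_i)|_w\ge1$, and let $c$ be the largest $|c(\sigma)|$. For $w|v$ with $v\in S$, the constant term of $\sigma/X_0$ at $P_i$ is at most $N_{iw}e^{-c(\sigma)T_i}$. By (c), its coefficient of order $J'$ is at most this bound times $(e^{cT_i}\rho_{iw})^{|J'|}$. So the coefficient of order $J$ of a good product is at most
$$\exp\Big(-\Theta\sum_i\mu_{vi}+m\Theta\,O(\delta)\Big)\prod_iN_{iw}^{d_i}(e^{cT_i}\rho_{iw})^{|J_i|},$$
apart from a factor $e^{O(\sum d_i)}$ at archimedean places. At the places outside $S$ we use $B_0$ and obtain the same bound without the weights.

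We integrate, using $\int\log N_{iw}=h'(P_i)$ and (5). This gives
$$h(f)\le m\Theta\big(\mathfrak h'(P)-\mu+O(\delta)\big)+O(E).$$
Compare with (6). Since $E/\Theta$ and $\delta$ are arbitrarily small, the proposition follows. ///

The next statement is a form of the Mordell–Lang theorem with moving subvarieties. For finitely generated groups it is due to McQuillan (see [L2, §2]).

**Lemma.** *The closure $Z$ of $x$ is a translate of an abelian subvariety $B$.*

*Proof.* Let $B$ be the identity component of the stabilizer of $Z$; it is defined over $\overline{\mathbf Q}$. Passing to $A/B$, we may assume that the stabilizer is finite, and we must show that $Z$ is a point.

Suppose not. Apply Proposition 1 with $N=0$, $S=\emptyset$ and $\mathcal L=\mathcal H$. For the flat metric, the left side of (3) is the integral over $Z$ of the squared norm of $\theta|_{TZ}$. No nonzero invariant vector field is tangent to $Z$. So (3) holds for $M=\mathcal H$, and hence for $M=c\mathcal H$ with some $c>1$. Thus $\mathfrak h(x)\ge c\,\mathfrak h(x)$. Then $x$ is defined over $\Omega_0$, a contradiction. ///

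We now let the forms depend on $x$. A *system over $x$* on $\Omega^N$ consists, for each $v\in S$, of finitely many weighted forms $\ell(z;Y)$ over $\overline{\mathbf Q}$. They have a fixed degree $a$ in the coordinates of $A$ and are linear in $Y$. Each family must contain all monomials of this bidegree, with weight $0$. We define $\|y\|'_w$ and $\mathfrak h'(y)$ as before, using $|\ell(x;y)|_w/\|x\|_w^a$.

Products of forms give systems on the tensor powers of $\Omega^N$. We identify a subspace with its Plücker vector, regarded as an alternating tensor.

Put $\mathbf F=\Omega_0(x)$, the function field of $Z$. Suppose that the line through $y$ is defined over $\mathbf F$. Its coordinates are then the values at $x$ of sections of a line bundle $D$ on $Z$ having no common divisorial zero. Put
$$\mathfrak g(y)=\mathfrak h_D(x)+\sum_{v\in S}\max\{c(\ell):\ell\text{ attached to }v,\ \ell(x;y)\ne0\}.$$
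Trivially
$$\mathfrak h'(y)\le\mathfrak g(y).\tag{7}$$

Suppose that $x$ is generic in $A$ over $\overline{\mathbf Q}$. Then $Z$ is a geometric generic fibre of $A\to A/B$, so it meets closed sets of codimension two over $\overline{\mathbf Q}$ in codimension at least two. For a line defined over $\overline{\mathbf Q}(x)$, we may therefore compute $D$ on $A$ instead of $Z$.

**Proposition 2.** *Let $0\ne y\in\Omega^N$. Let $E_d$ be the smallest subspace defined over $\mathbf F$ containing $y^{\otimes d}$, and let $r_d=\dim E_d$. Then*
$$\mathfrak h'(y)\ge\liminf_{d\to\infty}\ \mathfrak g(E_d)/(d\,r_d).$$

*Proof.* Let $Y$ be the closure of $P=(x,y)$ in $A\times\mathbf P^{N-1}$. Its projection $\pi:Y\to Z$ is surjective. Put $g=\dim Z$, $n=\dim Y=g+e$ and $L=\mathcal O(1)$. Define $\nu>0$ and $\Lambda\in{\rm NS}(Z)_{\mathbf Q}$ by the equalities of cycle classes
$$\pi_*(L^e)=\nu,\qquad\pi_*(L^{e+1})=(e+1)\nu\Lambda.$$

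The dual of $E_d$ is the space of forms of degree $d$ on the generic fibre of $\pi$. For large $d$, the sheaf $\mathcal V_d=\pi_*\mathcal O_Y(d)$ is torsion-free and generated by the monomials. Hence the bundle $D$ belonging to $E_d$ is $\det\mathcal V_d$. For line bundles $D'$ on $Z$, compare the coefficients of $j^{g-1}$ in
$$\chi(Y,\mathcal O(d)\otimes\pi^*D'^j)=\chi(Z,\mathcal V_d\otimes D'^j).$$
This gives $c_1(\mathcal V_d)/(dr_d)\to\Lambda$. Therefore
$$\frac{\mathfrak g(E_d)}{dr_d}=\mathfrak h_\Lambda(x)+\sum_v\frac{s'_v(d)}{dr_d}+o(1),\tag{8}$$
where $s'_v(d)$ is the largest weight of a basis of $E_d^*$ consisting of monomials in the forms $\ell$ attached to $v$.

We apply Proposition 1 to $\mathcal L=\mathcal H^C\boxtimes L$, with $C$ large. As forms we take the $\ell$ multiplied by monomials of degree $C-a$ on $A$, with the weights $c(\ell)$. Then $\mathfrak h'(P)=\mathfrak h'(y)+C\mathfrak h(x)$.

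Multiply a basis of weight $s'_v(d)$ by a monomial basis of the forms of degree $(C-a)d$ on $Z$. The products are linearly independent in $R_d$. For large $d$ their number is $(1-O(1/C))\dim R_d$. Complete them to a basis by monomials of weight $0$. We obtain
$$\mu\ge\liminf\sum_v s'_v(d)/(dr_d)-O(1/C).\tag{9}$$

It remains to choose $M$. If $g=0$, any $M$ will do. Otherwise put $\beta=C\mathcal H+\Lambda$ on $Z$. In cohomology,
$$\pi_*e^{c_1(\mathcal L)}=\frac{\nu}{e!}\,e^{\beta}\,(1+\text{terms of codimension at least }2),$$
where the last factor does not depend on $C$. Hence the left side of (3), divided by $\int_Yc_1(\mathcal L)^n$, equals $|\theta|_Z|^2_\beta\,(1+O(C^{-2}))$.

By Poincaré reducibility, every ample rational class on $Z$ extends to an ample class on $A$. So (3) holds for an ample $M$ restricting to $(1-cC^{-2})\beta$, with $c$ a large constant. For this class,
$$\mathfrak h_M(x)=C\mathfrak h(x)+\mathfrak h_\Lambda(x)+O(1/C).$$
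Now combine Proposition 1 with (8) and (9), and let $C\to\infty$. ///

**Proposition 3.** *Let $W\subset\Omega^N$ be a subspace of dimension $r$ defined over $\overline{\mathbf Q}(x)$. It has a basis $y_1,\dots,y_r$, with $\lambda_i=\mathfrak h'(y_i)$ nondecreasing, such that:*

(i) *if $p\in W^{\otimes j}$ has a nonzero coordinate on $y_{i_1}\otimes\dots\otimes y_{i_j}$, then $\mathfrak h'(p)\ge\lambda_{i_1}+\dots+\lambda_{i_j}$;*

(ii) *if $s=r$ or $\lambda_s<\lambda_{s+1}$, then the span $U$ of $y_1,\dots,y_s$ is defined over $\overline{\mathbf Q}(x)$, and $\mathfrak g(U)=\lambda_1+\dots+\lambda_s$.*

*In particular, if $0\neq y\in W$ lies in no proper subspace of $W$ defined over $\overline{\mathbf Q}(x)$, then*
$$r\,\mathfrak h'(y)\ge\mathfrak g(W).\tag{10}$$

*Proof.* At each place, the norm $\|\cdot\|'_w$ on $W_k$ is defined by the $r$ forms with the largest weighted determinant, up to a bounded factor at archimedean places. So the Absolute Minkowski Theorem gives, for almost all $k$, a basis with
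$$\sum h'(y_i)\le h'(y_1\wedge\dots\wedge y_r)+O(1).$$
The $h'(y_i)$ are nonnegative and their sum is $O(T_k)$. After scaling, these vectors therefore define a basis of $W$.

Put $\vartheta_w=\prod\|y_i\|'_w/\|y_1\wedge\dots\wedge y_r\|'_w$, multiplied by $r!$ at archimedean places. Then $\int\log\vartheta_w=O(1)$. Hadamard's inequality gives
$$|t_i|_w\|y_i\|'_w\le\vartheta_w\Big\|\sum t_jy_j\Big\|'_w .$$
Apply this in each factor of a tensor in turn. The product formula for the nonzero coordinate then gives (i).

For (ii), put $p=y_1\wedge\dots\wedge y_s$ and $\lambda=\lambda_1+\dots+\lambda_s$, so that $\mathfrak h'(p)=\lambda$. Let $\varphi_I$ be the coordinates on $\bigwedge^sW$ in our basis, and give $\varphi_I$ the weight $\sum_{i\in I}\lambda_i$. For $I\ne\{1,\dots,s\}$ this weight exceeds $\lambda$.

Let $V\subset\mathbf P(\bigwedge^sW)$ be the smallest variety over $\mathbf F$ containing the point $p$, and let $e$ be its dimension. Suppose that $p$ is not defined over $\mathbf F$. Then $V$ has, over $\Omega$, a component of dimension $e$ other than $\{p\}$. Some $\varphi_I$ with $I\ne\{1,\dots,s\}$ does not vanish identically on this component.

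Let $E_d$ be attached to $p$ as in Proposition 2. The monomials of degree $d$ divisible by $\varphi_I^{\lceil d/2\rceil}$ span a subspace of $E_d^*$ of dimension $\gg d^e\gg r_d$. Hence, for large $d$, the space $E_d^*$ has a monomial basis of total weight at least $dr_d(\lambda+c)$, with $c>0$ fixed. The corresponding Plücker coordinate of $E_d$ is nonzero. By (i) and (7),
$$\mathfrak g(E_d)\ge\mathfrak h'(E_d)\ge dr_d(\lambda+c).$$
This contradicts Proposition 2.

So $p$ is defined over $\mathbf F$. Then $r_d=1$ and $\mathfrak g(E_d)=d\,\mathfrak g(p)$. Proposition 2 and (7) now give $\mathfrak g(p)=\lambda$.

It remains to descend from $\mathbf F$ to $\overline{\mathbf Q}(x)$. The image of $x$ in $A/B$ generates a field $F_0\subset\Omega_0$ over $\overline{\mathbf Q}$. The variety $Z$ is defined over $F_0$, and $F_0(Z)=\overline{\mathbf Q}(x)$. The group ${\rm Aut}(\Omega_0/F_0)$ acts on $\mathbf F=\Omega_0(Z)$ with fixed field $\overline{\mathbf Q}(x)$. Each of its elements $\tau$ preserves $W$ and the forms $\ell(x;\cdot)$. It acts trivially on ${\rm NS}(Z)_{\mathbf Q}$, since all these classes come from $A$. Hence
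$$\mathfrak h'(\tau p)\le\mathfrak g(\tau p)=\mathfrak g(p)=\lambda .$$
By (i), $\tau p$ is proportional to $p$. This proves (ii).

Finally, let $y$ be as in the last assertion. By (ii) it does not lie in the span of those $y_i$ with $\lambda_i<\lambda_r$. So (i) gives $r\,\mathfrak h'(y)\ge r\lambda_r\ge\sum\lambda_i=\mathfrak g(W)$. ///

*Proof of Theorem 2.* Twisting $L$ by a power of $\pi^*\mathcal H$ changes both sides of (2) equally. So we may assume that $\pi_*L$ is generated by global sections $s_1,\dots,s_N$.

Suppose the theorem false. There are only countably many sections of the bundles $L\otimes\pi^*\mathcal H^a$ over $\overline{\mathbf Q}$. So there is a sequence $P_k$ such that each nonzero section vanishes at finitely many terms, and (2) fails at $P_k$ with $k$ in place of $O(1)$. Then $T_k=h(P_k)\to\infty$, and $x=\pi P$ is generic in $A$ over $\overline{\mathbf Q}$.

The vector $y=(s_j(P))$ lies in the subspace $W\subset\Omega^N$ dual to the generic stalk of $\pi_*L$. It lies in no proper subspace of $W$ defined over $\overline{\mathbf Q}(x)$.

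After clearing denominators, the given bases are of the form $\ell_{vj}(z;s_1,\dots,s_N)$. Give $\ell_{vj}$ the weight $c_{vj}=\lim\lambda_v(D_{vj},P_k)/T_k$, and add the monomials with weight $0$. The Plücker coordinates of $W$ generate $\det\pi_*L$ in codimension one. Hence
$$\mathfrak g(W)\ge\mathfrak h_{\det\pi_*L}(x)+\sum c_{vj}.$$

Choose an adelic metric on $L$ for which the $s_j$ have norm at most $1$, and put $b_w=-\log\max_j\|s_j(P_k)\|_w\ge0$. Then $\int b_w=h_L(P_k)-h(y_k)+O(1)$. Since the section given by $\ell_{vj}$ vanishes on $D_{vj}$, we have
$$\log\|y_k\|'_w\le\log\|y_k\|_w+b_w+o(T_k)$$
uniformly for $w$ above $S$. Thus $\mathfrak h'(y)\le\mathfrak h_L(P)$. Now (10) contradicts the failure of (2). ///

*Proof of Theorem 3.* Twisting $\mathcal E$ by a power of $\mathcal H$ shifts both sides equally. So we may assume that $\mathcal E$ is a subbundle of $\mathcal O^N$. Apply Proposition 3 with $S=\emptyset$, $T_k=h(x_k)$ and $W=\mathcal E_x$. By (i), we have $\lambda_i=\lim\lambda_i(x_k)/T_k$.

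A saturated subsheaf $\mathcal F$ of rank $s$ gives a subspace $U$ with $\mathfrak g(U)=-\deg\det\mathcal F$, and saturation does not decrease the degree. By (7) and (i), $\mathfrak g(U)\ge\lambda_1+\dots+\lambda_s$. By (ii), equality is attained at every vertex of the polygon of the $\lambda_i$. Hence $\lambda_i=-\mu_i$. This holds for every nonprincipal ultrafilter, so the sequences converge. ///

*Proof of Theorem 1.* We may enlarge $S$, taking the coordinates as forms at the new places. So assume that $|u^\alpha|_v=1$ for all $v\notin S$ and all $(z,u)\in\Gamma$.

If the theorem is false, there is a sequence $(x,y)$ of solutions of (1), with $T_k=\log H(x_k)H(y_k)\to\infty$, which satisfies no nontrivial relation $L'(x;y)=0$.

Fix $v\in S$. For a polynomial $f$ and a nonzero linear form $L$ with polynomial coefficients, put
$$[f]=\lim\frac{\log[f]_v(x_k)}{T_k},\qquad\nu_v(L)=\lim\frac1{T_k}\max_{w|v}\log\frac{|L(x_k;y_k)|_w}{\|y_k\|_w}.$$
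The number $\nu_v(L)$ is finite by Liouville's inequality. We have $[ff']=[f]+[f']$ and $\nu_v(fL)\le[f]+\nu_v(L)$, and $\nu_v$ of a sum is at most the larger of the two values. Put $e_v=\sum_j\nu_v(L_{vj})-[\Delta_v]$. Then (1) gives
$$\sum_ve_v\le-n\,\mathfrak h(y)-\epsilon.\tag{11}$$

We first make the forms triangular. Let $(m_{jl})$ be their matrix, and start with the bounds $b_j=\nu_v(L_{vj})$. Choose an entry for which $[m_{jl}]-b_j$ is largest. For $i\ne j$, replace $L_{vi}$ by $m_{jl}L_{vi}-m_{il}L_{vj}$, and $b_i$ by $b_i+[m_{jl}]$. The inequalities $\nu_v(L_{vi})\le b_i$ persist, and $\sum b_j-[\det]$ is unchanged. Continue with the remaining rows and columns. After renumbering, we reach forms $L^*_j=\sum_{l\ge j}p_{jl}Y_l$ with
$$[p_{jl}]\le[p_{jj}],\qquad\sum_j\big(\nu_v(L_j^*)-[p_{jj}]\big)\le e_v .$$

Let $I=[-R,R]^t\cap\mathbf Z^t$. We take the monomials $U^\alpha Y_l$, $\alpha\in I$, as new variables. Order them by $[U^\alpha]$, breaking ties first in favour of smaller $l$ and then lexicographically in $\alpha$. The leading monomial of $L_j^*$ is then some $U^{\alpha_j}Y_j$, with $[U^{\alpha_j}]=[p_{jj}]$.

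Replace $U^\alpha Y_j$ by $U^{\alpha-\alpha_j}L_j^*$ whenever the latter involves only our variables. This is possible for all but $O(R^{t-1})$ of them. The resulting forms $\ell$ have distinct leading monomials, so they are a basis over $\overline{\mathbf Q}(A)$. Since $\sum_{\alpha\in I}[U^\alpha]=0$, we get
$$\sum_\ell\nu_v(\ell)\le|I|\,e_v+O(R^{t-1}).\tag{12}$$
Multiplying by powers of a nonzero coordinate of $A$, we may give all these forms the same degree on $A$.

The vector $\tilde y=(u^\alpha y_l)$ satisfies no linear relation over $\overline{\mathbf Q}(z)$. Put $m_v=\max_{\alpha\in I}[U^\alpha]$, give $\ell$ the weight $m_v-\nu_v(\ell)$, and add the monomials with weight $0$. For this system over $z$ we have $\mathfrak h'(\tilde y)=\mathfrak h(y)+\sum m_v$. Applying (10) to the whole space, we find
$$\sum_v\sum_\ell\nu_v(\ell)\ge-n|I|\,\mathfrak h(y).$$
For large $R$ this contradicts (11) and (12). ///

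*Proof of the corollaries.* In Corollary 1, the map $\pi$ is finite and flat over the complement of a set of codimension two. Hence $\det\pi_*L^d=(\operatorname{Nm}L)^d\otimes\det\pi_*\mathcal O_X$ for all $d\in\mathbf Z$. Apply Theorem 2 with $S=\emptyset$ to $L^{d}$ and $L^{-d}$, divide by $d\nu$, and take $d$ large.

In Corollary 2, the class $K_X+rL-\pi^*\det\pi_*L$ is a combination of prime divisors $D$ whose images have codimension at least two. For each of them, $\pi_*\mathcal O(-D)$ has rank one and trivial determinant. So Theorem 2 gives $-O(1)\le h_D\le\epsilon h+O(1)$ outside a proper closed subset. It remains to substitute in (2).

In Corollary 3, write $f=f_1/f_0$ with forms $f_0,f_1$ of the same degree. Suppose that a convergent $p/q$ of $f(P)$ is followed by a partial quotient exceeding $H(P)^\epsilon$. Then $q|qf(P)-p|<H(P)^{-\epsilon}$, and $H(p/q)\ll H(P)^{c}$ for a fixed $c$. Apply Theorem 1 at the real place to $y=(q,p)$ and the forms $f_1Y_1-f_0Y_2$ and $f_0Y_1$, with a smaller $\epsilon$.

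Apart from finitely many $P$, we find $p/q=\varphi(P)$, where $\varphi\ne f$ belongs to a finite set of rational functions. Then $|f(P)-\varphi(P)|<H(P)^{-\epsilon}$. By Siegel's theorem this has finitely many solutions, and the same theorem bounds the integer part of $f(P)$. The last assertion follows because the product of the numbers $|a_i|+1$, over the partial quotients $a_i$, is at least $H(f(P))$. ///

**Remark 1.** For $G=A$, the group $\Gamma$ was used only to ensure that $x_k/\sqrt{T_k}$ converges in the Néron–Tate norm. Hence, for each $\epsilon$, there is $\delta>0$ such that Theorem 2 holds whenever $\pi P=\gamma+x'$, with $\gamma\in\Gamma$ and $\hat h(x')\le\delta(1+\hat h(\gamma))$. It suffices to take $\delta=1/k$ in the sequence of counterexamples.

**Remark 2.** Let $\pi$ be generically finite, and let $D$ be an effective divisor on $X$ whose norm is ample. Consider the $x\in A(K)$ whose fibre contains an algebraic point $P$ which is $S$-integral with respect to $D$. These $x$ are not Zariski dense. Indeed, outside a proper closed subset we have $h(P)\ll h(x)+1$, so Corollary 1 gives $h_D(P)\ge c\,h(x)-O(1)$ with $c>0$. On the other hand, integrality and [F, Theorem 2] give $h_D(P)\le\epsilon h(x)+O(1)$. Here $D$ itself need not be ample, nor even big.
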